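# The irreducible decomposition of the Turaev–Viro TQFT in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Petit split the Turaev–Viro state spaces of a spherical fusion category into blocks, using its universal grading. We determine how far these spaces split as representations of the mapping class group when the genus is large. For every spherical fusion category, the dimension of the commutant is the number of indecomposable bimodule categories. For a class that contains all unitary categories and their Galois conjugates, we find all irreducible summands and their multiplicities. As consequences, we prove the conjecture that Lagrangian algebras span the modular invariants in large genus, and we show that the Turaev–Viro invariants of closed 3-manifolds determine the category up to Morita equivalence.

## 1. Introduction

We work over $\mathbb C$. Let $\mathrm{Mod}_g$ be the mapping class group of the closed oriented surface $\Sigma_g$. It acts on the Turaev–Viro space $TV_g(\mathcal C)$ of a spherical fusion category $\mathcal C$. A central extension of it acts on the Reshetikhin–Turaev space $V_g(\mathcal B)$ of a modular category $\mathcal B$. Module categories are semisimple and are counted up to equivalence.

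### Previous results

Petit [Pe] proved that
$$TV_g(\mathcal C)=\bigoplus_{x\in[\Sigma_g,B\Gamma_{\mathcal C}]}\mathcal H_{\mathcal C}(\Sigma_g,x),$$
where $\Gamma_{\mathcal C}$ is the universal grading group and $\mathcal H_{\mathcal C}$ is a homotopy quantum field theory. Turaev and Virelizier [TV1] constructed such theories for general group-graded categories. Summing the blocks over $\mathrm{Mod}_g$-orbits gives subrepresentations. They need not be irreducible, and there is only one block if $\Gamma_{\mathcal C}=1$.

The following is known about finer decompositions.

* The representations $V_g(\mathcal B)$ are always semisimple (Godfard [Go]).
* Lagrangian algebras give invariant vectors, and module categories give intertwiners [FRS, KR, AF]. Romaidis and Runkel [RR] proved that if all $V_g(\mathcal B)$ are irreducible, then $\mathcal B$ has only one Morita class of simple non-degenerate algebras.
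* The invariants or the commutant have been determined in special families. These include $SU(2)_k$ with $k+2$ prime [Ro], some other levels [Ko], untwisted finite gauge theory in large genus [Li, DT], and abelian theories related to codes [NRS].
* It is conjectured that Lagrangian algebras span the invariants in large genus; see [DS] and [Ba, §3.1]. This is still taken as an assumption in [SM].
* Modular data do not determine a modular category [MS]. Neither do the invariants of all links with at most two components [LT].

### New results

"For $g\gg0$" means for all $g$ beyond a bound that depends on the categories. A modular category is *positive* if its simple objects have positive dimensions. Unitary categories are positive.

**Theorem A.** *The following hold for $g\gg0$.*

1. *If $\mathcal B$ is positive and anomaly-free, the functionals $\chi_L$ of §4, indexed by the isomorphism classes of Lagrangian algebras $L$, form a basis of the invariant functionals on $V_g(\mathcal B)$.*
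2. *For arbitrary spherical fusion categories $\mathcal C,\mathcal C'$,*
$$\dim TV_g(\mathcal C)^{\mathrm{Mod}_g}=\#\{\text{indecomposable }\mathcal C\text{-module categories}\},$$
$$\dim\mathrm{Hom}_{\mathrm{Mod}_g}(TV_g(\mathcal C),TV_g(\mathcal C'))=\#\{\text{indecomposable }(\mathcal C,\mathcal C')\text{-bimodule categories}\}.$$
3. *For an arbitrary modular category $\mathcal B$, the dimension of the commutant of $V_g(\mathcal B)$ is the number of indecomposable $\mathcal B$-module categories. So $V_g(\mathcal B)$ is irreducible if and only if this number is $1$.*

Call $\mathcal B$ *tame* if every connected étale algebra in $\mathcal B\boxtimes\mathcal B^{\rm rev}$ has trivial twist. Positive categories, their Galois conjugates, and categories whose twists have odd order are tame (§4.1). For a connected étale algebra $A$, the category $\mathcal B_A^0$ of local modules is a *condensate* of $\mathcal B$. Let $G_{\mathcal F}$ be the finite group of isomorphism classes of braided autoequivalences of $\mathcal F$. There is a natural map $\mathrm{Aut}(A)\to G_{\mathcal B^0_A}$.

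**Theorem B.** *Let $\mathcal B$ be tame and $g\gg0$. There are pairwise non-isomorphic irreducible representations $\mathcal W_g(\mathcal F,\tau)$, indexed by the condensates $\mathcal F$ up to equivalence and by $\tau\in\mathrm{Irr}\,G_{\mathcal F}$, such that*
$$V_g(\mathcal B)\cong\bigoplus_{A}\ \bigoplus_{\tau\in \mathrm{Irr}\,G_{\mathcal B_A^0}}\tau^{\mathrm{Aut}(A)}\otimes \mathcal W_g(\mathcal B_A^0,\tau).$$
*Here $A$ runs over the isomorphism classes of connected étale algebras in $\mathcal B$. When $\mathcal B$ is the centre $Z(\mathcal C)$, this is the decomposition of $TV_g(\mathcal C)$ into irreducibles.*

**Theorem C.**

1. *Spherical fusion categories $\mathcal C,\mathcal C'$ are Morita equivalent as fusion categories if and only if $TV_g(\mathcal C)\cong TV_g(\mathcal C')$ as representations for $g\gg0$. In particular, they are Morita equivalent if their Turaev–Viro invariants agree on all closed oriented 3-manifolds.*
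2. *Two positive modular categories with the same Reshetikhin–Turaev invariants of closed oriented 3-manifolds are equivalent as ribbon categories.*

By Theorem C(1), Theorem B decomposes $TV_g(\mathcal C)$ as soon as *some* spherical structure on $\mathcal C$ has a tame centre.

**Examples.** The category $\mathrm{Rep}(\mathfrak S_3)$ has trivial universal grading, so Petit's theorem gives one block. Its centre has eight connected étale algebras [Da] and two braided autoequivalences [NR]. The condensates are the centre itself, $Z(\mathrm{Vec}_{\mathbb Z/3})$, $Z(\mathrm{Vec}_{\mathbb Z/2})$ twice, and $\mathrm{Vec}$ four times. Theorem B gives twelve irreducible summands, in seven isomorphism classes with multiplicities $4,2,2,1,1,1,1$.

For $SU(2)_k$, combine Theorem A(3) with the ADE classification [Os]. For $g\gg0$ the representation is irreducible if $k$ is odd or $k=2$. It has exactly three irreducible summands if $k=10,16,28$, and exactly two for all other even $k$. This answers, in large genus, the question of [AF] on how far these representations split.

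**Limitations.** The bound on $g$ is not effective. Some bound is needed, since Theorem A(3) fails in genus one [RR]. We prove Theorem B only for tame categories. Theorems A(2), A(3) and C(1) need no such hypothesis.

**Method.** The coinvariants of all genera form a commutative graded ring, analogous to the ring of components in [EVW]. In §3 we show that it stabilizes. In §§4–5 we show that the stable ring is reduced and that each of its characters comes from a unique algebra. In §6 we deduce the theorems by counting.

## 2. Conventions and quoted results

For general facts on fusion categories we refer to [EGNO]. Let $\mathcal B$ be modular, with set of simple objects $I$, braiding $c$, twists $\theta_x$, and dimensions $d_x$. The $d_x$ are real and nonzero. Put
$$D=\Big(\sum d_x^2\Big)^{1/2}>0,\qquad p_\pm=\sum\theta_x^{\pm1}d_x^2,\qquad \xi=p_+/D,\qquad c^2_{X,Y}=c_{Y,X}c_{X,Y}.$$
We call $\mathcal B$ *anomaly-free* if $\xi=1$.

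### 2.1 TQFT

The facts below are in [Tu, BK]; see also [RR, §2]. The central generator of the extended mapping class group acts on $V_g(\mathcal B)$ by a fixed power of $\xi$. There is a natural equivariant isomorphism
$$V_g(\mathcal D\boxtimes\mathcal E^{\rm rev})\cong V_g(\mathcal D)\otimes V_g(\mathcal E)^*.\tag{2.1}$$
The centre $Z(\mathcal C)$ is anomaly-free [Mü], and $TV_g(\mathcal C)\cong V_g(Z(\mathcal C))$ [TV2].

Suppose $\mathcal B$ is anomaly-free. Then $\mathrm{Mod}_g$ itself acts on $V_g=V_g(\mathcal B)$. A compact oriented 3-manifold containing a coloured ribbon graph defines a vector in the state space of its boundary. This vector is natural under homeomorphisms and respects the graphical calculus inside any ball. We identify
$$V_g=\bigoplus_{x_1,\dots,x_g\in I}\mathrm{Hom}(\mathbf 1,x_1\otimes x_1^*\otimes\dots\otimes x_g\otimes x_g^*).$$
Here $v$ corresponds to the standard handlebody containing one coupon $v$ and one strand through each handle. The action of $\mathrm{Mod}_g$ is generated by two kinds of operators:

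* the twists $\theta_{x_k}$ and $\theta_{x_k^*\otimes x_{k+1}}$;
* the operators $s_k$, which apply $\sum_y (d_y/D)\,h_{x_k,y}$ to the $k$-th pair of strands.

In the second formula $h_{x,y}:x\otimes x^*\to y\otimes y^*$ is the clasp
$$h_{x,y}=(1\otimes1\otimes\mathrm{ev}_x)(1\otimes c^2_{y^*,x}\otimes1)(\mathrm{coev}_y\otimes1\otimes1).$$

### 2.2 Étale algebras

The facts below are in [KO, DMNO]. An algebra $A$ is *connected* if $\mathrm{Hom}(\mathbf 1,A)=\mathbb C$, and *étale* if it is commutative and separable. Write $\mu$ for the product, also when iterated, and $\epsilon:A\to\mathbf 1$ for the retraction of the unit.

A connected commutative algebra is étale exactly when $\epsilon\mu$ is non-degenerate and the dual copairing $\kappa:\mathbf 1\to A\otimes A$ satisfies $\mu\kappa\ne0$. The copairing is central: $a\kappa=\kappa a$.

The category $\mathcal B^0_A$ is non-degenerate and Witt equivalent to $\mathcal B$. Its Frobenius–Perron dimension is $\mathrm{FPdim}(\mathcal B)/\mathrm{FPdim}(A)^2$. Étale algebras in $\mathcal B^0_A$ are the same as étale algebras over $A$, with the same local modules.

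The algebra $A$ is *Lagrangian* if $\mathcal B_A^0=\mathrm{Vec}$. Let $\mathrm{Lag}(\mathcal B)$ be the set of isomorphism classes of Lagrangian algebras. It is nonempty exactly when $\mathcal B$ is Witt trivial. The set $\mathrm{Lag}(Z(\mathcal C))$ is in bijection with the finite set of indecomposable $\mathcal C$-module categories [DMNO, Prop. 4.8].

If $\theta_A=1$, then $\mu\kappa=\dim A$ and $\mathcal B_A^0$ is modular [KO, Thm. 4.5]. Its dimension function is $\dim(-)/\dim A$, its global dimension is $D^2/(\dim A)^2$, and its Gauss sums are $p_\pm/\dim A$. Moreover $\dim A>0$. Indeed, Frobenius reciprocity gives
$$D^2\dim A=\sum_xd_x\dim(A\otimes x)=\sum_W(\dim W)^2,$$
where $W$ runs over the simple $A$-modules.

In §§3–5, $\mathcal B$ is anomaly-free.

## 3. Stability

### 3.1 A nilpotence theorem

The next result holds in any braided fusion category. It is an analogue of the Bergman–Isaacs theorem for finite groups. Its first step is modelled on Regev's counting argument for polynomial identities.

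**Proposition 3.1.** *There is an integer $n$ such that $N^n=0$ for every commutative non-unital algebra $N$ in $\mathrm{Ind}\,\mathcal B$ with $\mathrm{Hom}(\mathbf 1,N)=0$.*

*Proof.* Let $P=\bigoplus_{x\in I}x$, and let $C=P\otimes P^*$ be the matrix coalgebra. For an algebra $N$, let
$$E(N)=\mathrm{Hom}(C,N)=\mathrm{Hom}(P,N\otimes P)$$
with the convolution product. It acts on $\mathrm{Hom}(P,W)$ for every left $N$-module $W$. By semisimplicity,
$$E(N)\cdot\mathrm{Hom}(P,W)=\mathrm{Hom}(P,NW).\tag{3.1}$$
If $B$ is a unital algebra, then $B\otimes P$ is a compact projective generator of its modules. So $\mathrm{Hom}(P,-)$ is an equivalence from $B$-modules to $E(B)$-modules.

For $Y\in\mathcal B$, the free commutative algebra on $Y$ is the sum of the braid group coinvariants of the powers $Y^{\otimes r}$. Let $B(Y)=\mathbf 1\oplus N(Y)$ be its quotient by the ideal generated by all copies of $\mathbf 1$ in positive degree. Then $\mathrm{Hom}(\mathbf 1,N(Y))=0$. Put $B=B(C)$ and $E=E(B)$.

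*Step 1: $E$ satisfies a polynomial identity.* By commutativity, for each $\sigma\in\mathfrak S_r$ there is a braid $\beta_\sigma$ such that
$$f_{\sigma(1)}\cdots f_{\sigma(r)}=\mu(f_1\otimes\dots\otimes f_r)\beta_\sigma\Delta\qquad\text{for all } f_i\in E,$$
where $\Delta:C\to C^{\otimes r}$ is the coproduct. The dimension of $\mathrm{Hom}(C,C^{\otimes r})$ grows at most exponentially. So for large $r$ the $r!$ morphisms $\beta_\sigma\Delta$ are linearly dependent. This gives a nonzero multilinear identity.

*Step 2: simple $E$-modules are finite-dimensional.* Since $E$ has countable dimension, a simple module has endomorphism ring $\mathbb C$. If it were infinite-dimensional, Jacobson density would make every matrix algebra a subquotient of $E$. This contradicts Step 1.

*Step 3: $N(C)$ kills every simple $B$-module $W$.* By Step 2, $W$ lies in $\mathcal B$. Let $B'$ be the image of $B$ in $W\otimes W^*$. Every nonzero ideal $J$ of $B'$ satisfies $JW=W$, so products of nonzero ideals are nonzero.

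By the main theorem of [CSZ], an algebra in a finite tensor category with no nonzero nilpotent ideal is a product of simple algebras. Hence $B'$ is simple. The image of $N(C)$ in $B'$ is an ideal containing no copy of $\mathbf 1$, so it is zero.

*Step 4.* By Step 3 and (3.1), $E(N(C))$ lies in the Jacobson radical of $E$. Let $a:C\to N(C)$ be the tautological element. Then $1-a$ is invertible. Since $a$ is homogeneous of degree one, $a^m=0$ for some $m$.

Now let $N$ be as in the statement. Each $f\in E(N)$ extends to an algebra map $N(C)\to N$ that carries $a$ to $f$. So $f^m=0$. By the Nagata–Higman theorem, $E(N)^n=0$ for $n=2^m-1$. Applying (3.1) repeatedly to $W=\mathbf 1\oplus N$ gives $N^n=0$. ∎

### 3.2 The ring of coinvariants

Let $R_g=(V_g)_{\mathrm{Mod}_g}$ be the space of coinvariants, and let $R=\bigoplus_{g\ge0}R_g$. A genus $g$ handlebody $H$ containing a ribbon graph has a class $[H]\in R_g$. This class does not depend on how $\partial H$ is identified with $\Sigma_g$.

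Boundary connected sum induces the map $V_g\otimes V_h\to V_{g+h}$ given by the tensor product of morphisms. Every mapping class has a representative that fixes a disc, so this map descends to coinvariants. It makes $R$ a commutative graded algebra.

Let $U\in R_1$ be the class of the empty solid torus. Attaching an empty 1-handle to a connected $H$ multiplies $[H]$ by $U$.

**Proposition 3.2.** *With $n$ as in Proposition 3.1, $R_g=UR_{g-1}$ for $g\ge n$.*

*Proof.* Let $Y=Y_1\oplus\dots\oplus Y_g$, where each $Y_i$ is a copy of $P$. For $\sigma\in\mathfrak S_g$ put $Y_\sigma=Y_{\sigma(1)}\otimes\dots\otimes Y_{\sigma(g)}$.

Given $f:Y_{\rm id}\to Y_\sigma$, place a coupon $f$ in a cube. Attach $g$ handles, the $i$-th carrying a strand that joins the two ends labelled $Y_i$. Call the result $H(f)$. The classes $[H(f)]$ span $R_g$. Define a linear map
$$\lambda:\mathrm{Hom}(Y_{\rm id},Y^{\otimes g})\to R_g/UR_{g-1}$$
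by $f\mapsto[H(f)]$ on the summands $Y_\sigma$ of $Y^{\otimes g}$, and by zero on the other summands. It is surjective and has two properties.

First, $\lambda(\beta f)=\lambda(f)$ for every braid $\beta$. Indeed, sliding the feet of the handles along the top face of the cube undoes the braid.

Second, $\lambda((\phi\otimes1)f')=0$ for every $\phi:\mathbf 1\to Y^{\otimes j}$ with $j\geq 1$. Indeed, a properly embedded disc missing the graph cuts $\phi$ and the first $j$ top feet off from the rest of the cube. A handle joins its two sides, so the disc is non-separating. The class therefore lies in $UR_{g-1}$.

By Proposition 3.1, $B(Y)$ vanishes in degree $g$. So $Y^{\otimes g}$ is the sum of the images of the morphisms $\beta-1$ and $\phi\otimes1$. By semisimplicity, every $f$ is a sum of morphisms that factor through these. Hence $\lambda=0$. ∎

A sequence of surjections between finite-dimensional spaces eventually consists of isomorphisms. This gives:

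**Corollary 3.3.** *The commutative algebra $\Omega=R/(U-1)=\varinjlim R_g$ is finite-dimensional, and $R_g\to\Omega$ is bijective for $g\gg0$.*

## 4. Boundary algebras

Let $\mathcal T$ be an additive, $\mathbb C$-linear, rigid symmetric monoidal category, with trivial twist. An object $L=\bigoplus_x M(x)\boxtimes x$ of $\mathcal T\boxtimes\mathcal B$ is the same as a linear functor $M:\mathcal B^{\rm op}\to\mathcal T$. One should think of $M(X)$ as $\mathrm{Hom}(X,L)$. We use element notation for multilinear identities in $\mathcal T$.

A commutative algebra structure on $L$ is the same as a lax braided monoidal structure on $M$, consisting of maps
$$\mu:M(X)\otimes M(Y)\to M(X\otimes Y),\qquad \mathbf 1\to M(\mathbf 1).$$

**Definition.** A *boundary algebra over $\mathcal T$* is a commutative algebra $L$ in $\mathcal T\boxtimes\mathcal B$ such that:

* **(B1)** the unit $\mathbf 1\to M(\mathbf 1)$ is invertible;
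* **(B2)** $\theta_L=1$;
* **(B3)** the pairings $\langle\,,\rangle:M(X^*)\otimes M(X)\to M(X^*\otimes X)\to M(\mathbf 1)=\mathbf 1$, induced by coevaluation, are perfect;
* **(B4)** $\sum_x d_x\dim M(x)=D$.

Let $\kappa_x:\mathbf 1\to M(x)\otimes M(x^*)$ be the copairing dual to (B3). For $v:\mathbf 1\to X_1\otimes\dots\otimes X_r$, put
$$\omega_v=M(v)\circ\mu:M(X_1)\otimes\dots\otimes M(X_r)\to\mathbf 1.$$
For $v$ in the summand $(x_1,\dots,x_g)$ of $V_g$, define
$$\chi_L(v)=\omega_v\circ(\kappa_{x_1}\otimes\dots\otimes\kappa_{x_g})\in\mathrm{End}_{\mathcal T}(\mathbf 1).$$
Then $\chi_L(v\otimes v')=\chi_L(v)\chi_L(v')$ and $\chi_L(\mathrm{coev}_x)=\dim M(x)$. Linear symmetric monoidal functors preserve boundary algebras and $\chi$.

Let $\mathcal L$ be the set of isomorphism classes of boundary algebras over the category $\mathrm{sVec}$ of finite-dimensional super vector spaces. We write $\Pi$ for the parity shift. Odd parts occur only when $\mathcal B$ is not positive.

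Each $L\in\mathcal L$ is a connected étale algebra in $\mathrm{sVec}\boxtimes\mathcal B$, because
$$\kappa=\sum_y d_y\,\kappa_y\boxtimes\mathrm{coev}_y,\qquad \mu\kappa=D.\tag{4.1}$$
By §2.2, the purely even members of $\mathcal L$ are exactly the Lagrangian algebras with trivial twist.

### 4.1 Counting boundary algebras

For an invertible object $w$, let $q(w)$ be the scalar $c_{w,w}$. In a ribbon category, $\theta_w=q(w)d_w$.

**Lemma 4.1.** *Let $L$ be a connected étale algebra in a braided fusion category. Let $\sigma$ be an automorphism of order two, with eigenobjects $A$ and $w$ for $1$ and $-1$. Then $A$ is connected étale, and $w$ is an invertible local $A$-module of order two with $q(w)=1$.*

*Proof.* The element $u=\mu(1\otimes\sigma)\kappa$ is a scalar. Centrality of $\kappa$ gives $au=u\sigma(a)$, so $u=0$. Writing $\kappa=\kappa_A+\kappa_w$, we get $\mu\kappa_A=\mu\kappa_w=\frac12\mu\kappa\ne0$. Hence $A$ is étale, and the product $p:w\otimes_Aw\to A$ has a section $s$.

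Associativity gives $p\otimes1\otimes1=1\otimes1\otimes p$ on $w^{\otimes_A4}$. Composing with $1\otimes1\otimes s$ gives $sp=1$. So $p$ is invertible. Commutativity of $L$ shows that $w$ is local and that $q(w)=1$. ∎

In any modular category, the twist of a connected étale algebra $L$ is an algebra automorphism. It preserves $\epsilon\mu$, and $\theta_{x^*}=\theta_x$, so $\theta_L^2=1$. If $\theta_L\ne1$, Lemma 4.1 gives $L=A\oplus w$ with $d_w=-1$ in $\mathcal B_A^0$. This cannot happen if the category is positive or if its twists have odd order. The condition $\theta_L=1$ is Galois invariant. This proves the claims about tameness in §1.

If $L\in\mathcal L$ is not even, apply Lemma 4.1 to its parity automorphism. We get
$$L=A\oplus\Pi w,\qquad q(w)=-1,\quad\theta_w=1,\quad d_w=-1.\tag{4.2}$$
Thus $D=2\dim A$, and $\mathcal B_A^0$ has global dimension $4$.

**Lemma 4.2.** *Let $\mathcal K$ be modular, of global or Frobenius–Perron dimension $4$. Let $w$ be invertible of order two, with $d_w=-1$ and $q(w)=\pm1$. Then the simple objects form a Klein four-group $\{\mathbf 1,w,e,ew\}$ with $d_e=1$. Only $\mathbf 1$ and $w$ centralize $w$, and $q(ew)=-q(e)q(w)$.*

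*Proof.* Monodromy with $w$ defines a faithful $\mathbb Z/2$-grading. Its two components have equal dimension in both senses. So the trivial component consists of $\mathbf 1$ and $w$, and the other has Frobenius–Perron dimension $2$.

Tensoring with $w$ negates dimensions, so it fixes no simple object. The second component therefore consists of two invertible objects $e$ and $ew$, where we may take $d_e=1$. Then $e^2\in\{\mathbf 1,w\}$ has dimension $1$, so $e^2=\mathbf 1$. The last formula holds because the monodromy of $e$ and $w$ is $-1$. ∎

**Proposition 4.3.**

1. *If $\mathcal B$ is positive, then $\mathcal L=\mathrm{Lag}(\mathcal B)$.*
2. *If $\mathcal B$ is Witt trivial, the non-even members of $\mathcal L$ are in bijection with the Lagrangian algebras of nontrivial twist. In particular $|\mathcal L|=|\mathrm{Lag}(\mathcal B)|$.*

*Proof.* Part 1 holds because $d_w=-1$ is impossible.

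For part 2, consider the connected étale algebras $A$ with trivial twist such that $\mathcal B_A^0$ is pointed on a Klein four-group whose nontrivial objects $e,b,f$ have
$$(d,q)=(1,1),\quad(-1,1),\quad(-1,-1).$$
Such an $A$ has dimension $D/2$. The objects $A\oplus b$ and $A\oplus\Pi f$ carry étale algebra structures over $A$, unique up to isomorphism. The first is Lagrangian with nontrivial twist. The second is a non-even boundary algebra. Each determines $A$. It remains to show that all algebras of these two kinds arise in this way.

Let $L=A\oplus\Pi w$ be as in (4.2). Lemma 4.2 gives $q(ew)=q(e)$. Since $\mathcal B^0_A$ is Witt trivial, it has a nontrivial simple object with $q=1$. Hence $q(e)=1$, as required.

Let $L=A\oplus w$ be Lagrangian with nontrivial twist. Then $\mathrm{FPdim}\,\mathcal B_A^0=4$, $q(w)=1$ and $\theta_w=-1$. By Lemma 4.2, $\theta_e=\theta_{ew}=q(e)$. So the Gauss sum of $\mathcal B^0_A$ is $2q(e)$. It also equals $D/\dim A>0$. Again $q(e)=1$. ∎

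### 4.2 Invariance

For even algebras the next result is essentially in [KR] and [RR, Prop. 3.3]. We give a proof that covers the super case, using the projector of [KO].

**Proposition 4.4.** *For $L\in\mathcal L$, the functional $\chi_L$ on $V_g$ is $\mathrm{Mod}_g$-invariant. Hence it defines an algebra homomorphism $\Omega\to\mathbb C$.*

*Proof.* Invariance under the twists follows from (B2). To treat $s_k$, put
$$t_x=\mu\circ(\kappa_x\boxtimes1_{x\otimes x^*}):x\otimes x^*\to L.$$
Then $\chi_L(v)=\epsilon\mu(t_{x_1}\otimes\dots\otimes t_{x_g})v$. So it suffices to prove
$$\sum_y\frac{d_y}{D}\,t_y\,h_{x,y}=t_x.\tag{4.3}$$
Identify $\mathrm{Hom}(x\otimes x^*,L)$ with $\mathrm{End}_L(L\otimes x)$. We show that both sides are the same projector.

The super spaces of module maps $L\otimes x\to L$ and $L\to L\otimes x$ are $M(x)$ and $M(x^*)$. Composition is the pairing (B3). Hence $t_x$ is the projector onto the sum of the simple summands isomorphic to $L$ or $\Pi L$.

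For an $L$-module $(W,\rho)$, the map $\rho'=\rho\,c^2_{L,W}=\theta_W\rho(1\otimes\theta_W^{-1})$ is a second action. Put
$$Q_W=D^{-1}\rho(1\otimes\rho')(\kappa\otimes1).$$
This is natural in $W$. By (4.1), the left side of (4.3) corresponds to $Q_{L\otimes x}$.

Centrality of $\kappa$ gives $Q_W\rho'=\rho(1\otimes Q_W)$. Commutativity gives $\rho'(1\otimes\rho)=\rho(1\otimes\rho')(c\otimes1)$, and hence also $Q_W\rho=\rho(1\otimes Q_W)$. So on a simple module, $Q_W$ is a scalar, and it vanishes unless $\rho'=\rho$. If $\rho'=\rho$, then $Q_W=1$ by (4.1). Thus $Q_W$ is the projector onto the local summands.

It remains to see that $L$ and $\Pi L$ are the only simple local modules. For even $L$ this is the Lagrangian property. In case (4.2), work in $\mathrm{sVec}\boxtimes\mathcal B^0_A$. There every simple $L$-module is free on a simple object $y$, because $\Pi w\otimes y\not\cong y$. It is local only if $y$ centralizes $w$. Lemma 4.2 finishes the proof. ∎

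### 4.3 Rigidity and separation

**Lemma 4.5.** *For a boundary algebra over $\mathrm{sVec}$, each $M(x)$ is purely even or purely odd. The same holds over any algebraically closed extension of $\mathbb C$.*

*Proof.* Let $\Delta$ be the Frobenius coproduct of $L$. Give the super space $\bigoplus_x\mathrm{End}(M(x))$ of all maps $L\to L$ the product $f*f'=\mu(f\otimes f')\Delta$. It is supercommutative, since $L$ is commutative and cocommutative. The map
$$f\mapsto(\mu\otimes1)(1\otimes f\otimes1)(1\otimes\Delta)$$
identifies it with the superalgebra of endomorphisms of the bimodule $L\otimes L$.

This bimodule is semisimple, because $L$ is separable. If it had a nonzero odd endomorphism, some product of two odd endomorphisms would be a nonzero idempotent. In a supercommutative algebra such a product has square zero. So every $\mathrm{End}(M(x))$ is even. ∎

Fix integers $m_x$ such that $m_{\mathbf 1}=1$, $m_{x^*}=m_x$, $\sum m_xd_x=D$, and $m_x=0$ whenever $\theta_x\neq1$. Let $M_x$ be the purely even or purely odd space of superdimension $m_x$. Put $G=\prod_{x\ne\mathbf 1}GL(M_x)$.

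Let $\mathfrak X$ be the affine superscheme of commutative associative products on $\bigoplus M_x\boxtimes x$ that have the given unit and satisfy (B3). It is of finite type. Each $v\in V_g$ defines a $G$-invariant regular function $L\mapsto\chi_L(v)$ on $\mathfrak X$.

**Proposition 4.6.**

1. *$\mathfrak X$ is an ordinary reduced scheme, and it is a finite disjoint union of open $G$-orbits.*
2. *The homomorphisms $\chi_L:\Omega\to\mathbb C$, for $L\in\mathcal L$, are distinct.*

*Proof.* (1) A tangent vector at a closed point $L$ is a normalized Hochschild 2-cocycle with values in $L$ or $\Pi L$. By separability it is the coboundary of some map $\phi$. Normalization forces $\phi$ to kill the unit. So $\phi$ lies in $\bigoplus_{x\ne\mathbf 1}\mathrm{End}(M_x)=\mathrm{Lie}\,G$, which is even.

Thus there are no odd tangent vectors, and $\mathfrak X$ is an ordinary scheme by Nakayama's lemma. At every closed point, its tangent space is that of the orbit. Hence $\mathfrak X$ is smooth and its orbits are open.

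(2) Suppose $\chi_L=\chi_{L'}$. Genus one gives the superdimensions of the $M(x)$. So by Lemma 4.5, $L$ and $L'$ are points of the same $\mathfrak X$.

The products and the copairings $\kappa_x$ embed $\mathfrak X$ as a closed subvariety of a representation of $G$. By (1) and reductivity, invariant polynomials separate its orbits. The product can be expressed through the tensors $\omega_v$ and $\kappa_x$. By the first fundamental theorem for general linear groups, the invariants are therefore generated by contractions along connected graphs, with tensors $\omega_v$ at the vertices and $\kappa_x$ on the edges.

Two moves simplify such a graph, and neither depends on the algebra.

* By commutativity, permuting the inputs of $\omega_v$ amounts to composing $v$ with a braid.
* An edge between distinct vertices can be contracted. Let $v=(\tilde v\otimes1)\mathrm{coev}:\mathbf 1\to X\otimes x$ with $\tilde v:x^*\to X$, and let $v':\mathbf 1\to x^*\otimes Y$. Since $\omega_v(f,\alpha)=\langle f\tilde v,\alpha\rangle$, contracting $\omega_v\otimes\omega_{v'}$ with $\kappa_x$ gives $\omega_{(\tilde v\otimes1)v'}$.

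Contract a spanning tree, and then reorder the inputs of the remaining vertex. The contraction becomes $L\mapsto\chi_L(v)$ for a fixed $v\in V_g$. So all invariants agree at $L$ and $L'$, and $L\cong L'$. ∎

## 5. Reconstruction

**Theorem 5.1.** *The map $(\chi_L)_{L\in\mathcal L}:\Omega\to\mathbb C^{\mathcal L}$ is an isomorphism. Hence, for $g\gg0$, the $\chi_L$ form a basis of the invariant functionals on $V_g$.*

*Proof.* By Corollary 3.3, $\Omega$ is a finite product of local algebras. Let $\Omega'$ be one of them. By Propositions 4.4 and 4.6(2), it suffices to show that $\Omega'=\mathbb C$ and that $\Omega\to\Omega'$ equals some $\chi_L$.

**Step 1: a universal boundary algebra.** We use the universal construction of [BHMV].

Define a symmetric monoidal category whose objects are finite sequences of objects of $\mathcal B$. A morphism $(X_1,\dots,X_r)\to(Y_1,\dots,Y_s)$ is a homeomorphism class of the following data:

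* a finite disjoint union of oriented handlebodies;
* disjoint parametrized discs in its boundary, $r$ of them called top and $s$ called bottom;
* a coloured ribbon graph with one end in each disc, coloured by the corresponding $X_i$ or $Y_j$.

Composition is gluing along discs, and the tensor product is disjoint union. Thus morphisms run from top to bottom, while coupons are read from bottom to top.

An endomorphism of the empty sequence has a value in $\Omega'$, namely the product of the classes of its components. Linearize the category. Divide by the tensor ideal of those morphisms all of whose completions to endomorphisms of the empty sequence have value zero. Then adjoin direct sums and summands. Call the result $\mathcal T$.

We have $\mathrm{End}_{\mathcal T}(\mathbf 1)=\Omega'$. Two kinds of relations hold in $\mathcal T$, since they hold for closed morphisms.

* The graphical calculus of $\mathcal B$ is valid inside any ball.
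* Attaching an empty 1-handle changes nothing. For a handle joining two components, this is the definition of the product of $R$. For a handle on a single component, it is the relation $U=1$.

Put $M(X)=(X)$, and let $M(f)$ be a cylinder containing the coupon $f$. This is a linear functor $\mathcal B^{\rm op}\to\mathcal T$. Let $\mu:(X,Y)\to(X\otimes Y)$ be a ball containing the identity coupon of $X\otimes Y$. Let the unit be a ball with one bottom disc, coloured $\mathbf 1$.

Associativity and unitality are clear. Commutativity holds because a half twist of the ball exchanges the two top discs and undoes a crossing. The remaining axioms hold as follows.

* (B1): the inverse of the unit is a ball with one top disc. One composite is the empty ball, of value $1$. The other differs from the identity by an empty 1-handle.
* (B2): a full twist of the cylinder undoes a twist of its strand.
* (B3): the pairing is a bent cylinder, and the oppositely bent cylinder is its copairing. In particular $\mathcal T$ is rigid.
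* (B4): $\dim M(x)$ is the class of $\mathrm{coev}_x\in V_1$. We have $\sum_x d_x\mathrm{coev}_x=D\,s_1(\mathrm{coev}_{\mathbf 1})$, whose class is $DU=D$.

So $M$ defines a boundary algebra $\mathbf L$ over $\mathcal T$. Gluing the bent cylinders $\kappa_{x_i}$ to the ball $\omega_v$ produces the standard handlebody. Therefore
$$\chi_{\mathbf L}(v)=[v]\in\Omega'.\tag{5.1}$$

**Step 2: each $M(x)$ is killed by a Schur functor.** Associativity and (B1) give
$$\langle h'f',fh\rangle=\langle f',f\rangle\langle h',h\rangle$$
for $f,h,f',h'$ in $M(X),M(Y),M(X^*),M(Y^*)$ respectively. By (B3), the map $\mu:M(X)\otimes M(Y)\to M(X\otimes Y)$ therefore has a left inverse.

So $M(x)^{\otimes r}\to M(x^{\otimes r})$ is split injective. It intertwines permutations with braids that lift them. For large $r$ we have $r!>\dim\mathrm{End}(x^{\otimes r})$, so chosen lifts of the $r!$ permutations are linearly dependent on $x^{\otimes r}$. Hence a nonzero ideal of $\mathbb C\mathfrak S_r$ kills $M(x)^{\otimes r}$.

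**Step 3: enough functors to super vector spaces.** *For every nonzero $T\in\mathcal T$ there are an algebraically closed field $k\supset\mathbb C$ and a linear symmetric monoidal functor $F:\mathcal T\to\mathrm{sVec}_k$ with $F(T)\neq0$.*

We follow Deligne [De, §2]. Embed $\mathcal T$ in the category of linear functors from $\mathcal T^{\rm op}$ to super vector spaces, with Day convolution. Evaluation at $\mathbf 1$ is exact and preserves direct sums. Let $A$ be a commutative algebra in this category, and let $W$ be a nonzero dualizable $A$-module.

Suppose that some symmetric power and some exterior power of $W$ both vanish. Then all large Schur functors of $W$ vanish, so $W^{\otimes r}=0$ for some $r$. By dualizability $W=0$, a contradiction. So, after replacing $W$ by $\Pi W$ if necessary, all $\mathrm{Sym}^rW$ are nonzero.

Let $\delta$ be the coevaluation of $W$, viewed as a degree two element of $\mathrm{Sym}_A(W\oplus W^*)$. Then $\delta^r$ is the coevaluation of $\mathrm{Sym}^rW$, so it is nonzero. Hence $1-\delta$ is not invertible, and
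$$A'=\mathrm{Sym}_A(W\oplus W^*)/(\delta-1)\ne0.$$
The tautological maps $A'\to A'\otimes_AW\to A'$ compose to $\delta=1$. Thus, after base change to a nonzero algebra, $W$ has a free summand of rank one, even or odd.

Apply this first to $T$. Then apply it repeatedly to each $M(x)$ and to the complements that arise. By Step 2 the rank of a free summand of $M(x)$ is bounded, so the process stops. We obtain $A\ne0$ over which every $M(x)$ is free and $T$ has a nonzero free summand.

The $M(x)$ generate $\mathcal T$ under tensor products, sums and summands. Let $k$ be an algebraic closure of a residue field of $A(\mathbf 1)$. Then $F=(A\otimes-)(\mathbf 1)\otimes_{A(\mathbf 1)}k$ has the required properties.

**Step 4: each $M(x)$ is even or odd of finite rank.** Let $m_x\in\mathbb C$ be the residue of $\dim M(x)\in\Omega'$. For every $F$ as in Step 3, $F(\mathbf L)$ is a boundary algebra, and $F(M(x))$ has superdimension $m_x$. At least one such $F$ exists. So the $m_x$ are integers satisfying the conditions of §4.3.

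By Lemma 4.5, every $F$ kills $\Lambda^{m_x+1}M(x)$ if $m_x\ge0$, and kills $\mathrm{Sym}^{1-m_x}M(x)$ if $m_x<0$. By Step 3, this object is zero in $\mathcal T$.

Taking its dimension gives $\prod_j(\dim M(x)-j)=0$, where $j$ runs over the integers from $0$ to $m_x$. All factors with $j\neq m_x$ are units of $\Omega'$. Hence $\dim M(x)=m_x$.

**Step 5: conclusion.** Let $M_x$, $G$ and $\mathfrak X$ be as in §4.3. Let $\mathcal R$ be the rigid symmetric category of super representations of $G$ generated by the $M_x$. It is semisimple.

By the first and second fundamental theorems of invariant theory, the morphisms between mixed tensor powers of $M_x$ are spanned by permutation diagrams. Their relations are generated by the value $m_x$ of a loop and by the vanishing of the exterior or symmetric power in Step 4. So there is a symmetric monoidal functor $\Phi:\mathcal R\to\mathcal T$ with $\Phi(M_x)=M(x)$; compare [O'S].

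Since $\mathcal R$ is semisimple, the functor $E\mapsto\mathrm{Hom}_{\mathcal T}(\Phi E,\mathbf 1)$ is represented by an ind-object $K$. The tensor product of $\mathcal T$ makes $K$ a supercommutative algebra. By duality,
$$\mathrm{Hom}_{\mathcal T}(\Phi E,\Phi E')=\mathrm{Hom}_K(K\otimes E,K\otimes E')^G,$$
compatibly with composition and tensor products. In particular $\Omega'=K^G\subset K$.

The product of $\mathbf L$ is therefore a $K$-point of $\mathfrak X$, that is, a homomorphism $\mathcal O(\mathfrak X)\to K$. By (5.1), it sends the function $L\mapsto\chi_L(v)$ to $[v]$.

By Proposition 4.6(1), these functions span a unital subalgebra of the algebra of functions on the finite set $\mathfrak X/G$. The classes $[v]$ span $\Omega'$. So $\Omega'$ is a local quotient of that subalgebra. It follows that $\Omega'=\mathbb C$, and that $[v]=\chi_L(v)$ for some point $L$ of $\mathfrak X$ and all $v$. ∎

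## 6. Proofs of the main theorems

All representations below are semisimple [Go]. In particular, invariant vectors and invariant functionals form spaces of the same dimension.

### Proof of Theorem A

Part 1 follows from Theorem 5.1 and Proposition 4.3(1).

By Proposition 4.3(2), the invariants of an anomaly-free Witt trivial category $\mathcal B$ have dimension $|\mathrm{Lag}(\mathcal B)|$ for $g\gg0$. Apply this to
$$Z(\mathcal C),\qquad Z(\mathcal C)\boxtimes Z(\mathcal C')^{\rm rev}\simeq Z(\mathcal C\boxtimes\mathcal C'^{\otimes\rm op}),\qquad \mathcal B\boxtimes\mathcal B^{\rm rev}\simeq Z(\mathcal B).$$
Parts 2 and 3 now follow from (2.1) and the bijection between Lagrangian algebras and module categories. ∎

### Lagrangian algebras in a product

Let $\mathcal D$ and $\mathcal F$ be non-degenerate braided fusion categories. Let $\mathrm{Con}(\mathcal D,\mathcal F)$ be the set of isomorphism classes of pairs $(A,\phi)$, where $A\in\mathcal D$ is connected étale and $\phi:\mathcal F\to\mathcal D_A^0$ is a braided equivalence. This is a finite $G_{\mathcal D}\times G_{\mathcal F}$-set. It is empty unless $\mathcal F\simeq\mathcal D$ or $\mathrm{FPdim}\,\mathcal F<\mathrm{FPdim}\,\mathcal D$. Also $\mathrm{Con}(\mathcal D,\mathcal D)=G_{\mathcal D}$.

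By [DNO, §3.2], Lagrangian algebras in $\mathcal D\boxtimes\mathcal E^{\rm rev}$ correspond naturally to isomorphism classes of triples $(A,A',\psi)$. Here $A\in\mathcal D$ and $A'\in\mathcal E$ are connected étale, and $\psi:\mathcal D_A^0\to\mathcal E_{A'}^0$ is a braided equivalence. So, as $G_{\mathcal D}\times G_{\mathcal E}$-sets,
$$\mathrm{Lag}(\mathcal D\boxtimes\mathcal E^{\rm rev})=\coprod_{\mathcal F}\big(\mathrm{Con}(\mathcal D,\mathcal F)\times\mathrm{Con}(\mathcal E,\mathcal F)\big)/G_{\mathcal F}.\tag{6.1}$$

### Proof of Theorem B

Choose representatives of the finitely many condensates of $\mathcal B$. By §2.2 they are modular, Witt equivalent to $\mathcal B$, and have the same $\xi$. A condensate of a condensate is again a condensate.

Let $\mathcal D$ and $\mathcal E$ be two of them. A connected étale algebra in $\mathcal D\boxtimes\mathcal E^{\rm rev}$ is also one in $\mathcal B\boxtimes\mathcal B^{\rm rev}$, so its twist is trivial. Applying this to the algebra $\bigoplus_x x^*\boxtimes\phi(x)$ shows that every braided equivalence $\phi$ between condensates is ribbon. Hence $G_{\mathcal D}$ acts on $V_g(\mathcal D)$ by recolouring graphs, and this action commutes with the mapping class group.

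By Theorem 5.1, Proposition 4.3(2) and (2.1), the intertwiners $V_g(\mathcal D)\to V_g(\mathcal E)$ have a basis indexed by $\mathrm{Lag}(\mathcal D\boxtimes\mathcal E^{\rm rev})$ for $g\gg0$. Since $\chi_L$ is defined canonically from $L$, the group $G_{\mathcal D}\times G_{\mathcal E}$ permutes this basis as it permutes the algebras.

Consider the indices $i=(\mathcal D,\rho)$ with $\rho\in\mathrm{Irr}\,G_{\mathcal D}$, and put
$$\mathcal V_i=\mathrm{Hom}_{G_{\mathcal D}}(\rho,V_g(\mathcal D)).$$
For $j=(\mathcal F,\tau)$, let $a_{ij}$ be the multiplicity of $\rho\boxtimes\tau^*$ in $\mathbb C[\mathrm{Con}(\mathcal D,\mathcal F)]$. If the indices are ordered by Frobenius–Perron dimension, the integer matrix $(a_{ij})$ is unitriangular. Permutation representations are self-dual, so (6.1) gives
$$\dim\mathrm{Hom}(\mathcal V_i,\mathcal V_{i'})=\sum_ja_{ij}a_{i'j}.\tag{6.2}$$

Work in the Grothendieck group of semisimple representations of the extended mapping class group, where the irreducibles form an orthonormal basis. Define virtual representations $\mathcal W_j$ by
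$$\mathcal V_i=\sum_ja_{ij}\mathcal W_j.$$
By (6.2), the $\mathcal W_j$ are orthonormal. So, up to sign, they are distinct irreducibles. The coefficient of $\mathcal W_j$ in the actual representation $\mathcal V_j$ is $1$, so every sign is positive. Put $\mathcal W_g(\mathcal F,\tau)=\mathcal W_j$.

Its multiplicity in $V_g(\mathcal B)$ is $\sum_\rho(\dim\rho)\,a_{(\mathcal B,\rho),j}$. This is the multiplicity of $\tau^*$ in $\mathbb C[\mathrm{Con}(\mathcal B,\mathcal F)]$. The $G_{\mathcal F}$-orbits of $\mathrm{Con}(\mathcal B,\mathcal F)$ correspond to the algebras $A$ with $\mathcal B^0_A\simeq\mathcal F$, and the stabilizers are the images of the groups $\mathrm{Aut}(A)$. By Frobenius reciprocity, the multiplicity is $\sum_A\dim\tau^{\mathrm{Aut}(A)}$. ∎

The proof also describes the summands. The constituents of $V_g(\mathcal F)$ that occur for no smaller condensate of $\mathcal F$ add up to $\bigoplus_\tau\tau\otimes\mathcal W_g(\mathcal F,\tau)$.

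### Proof of Theorem C

Put $\ell(\mathcal D,\mathcal E)=|\mathrm{Lag}(\mathcal D\boxtimes\mathcal E^{\rm rev})|$. Let $\pi_{\mathcal D,\mathcal F}$ be the permutation character of $G_{\mathcal F}$ on $\mathrm{Con}(\mathcal D,\mathcal F)$. By (6.1),
$$\ell(\mathcal D,\mathcal E)=\sum_{\mathcal F}\langle\pi_{\mathcal D,\mathcal F},\pi_{\mathcal E,\mathcal F}\rangle.$$

Suppose that $\mathcal D$ and $\mathcal E$ are both centres of spherical categories, or are both positive with the same $\xi$. By Theorem A, for $g\gg0$ we have, in the Grothendieck group,
$$\|V_g(\mathcal D)-V_g(\mathcal E)\|^2=\ell(\mathcal D,\mathcal D)-2\ell(\mathcal D,\mathcal E)+\ell(\mathcal E,\mathcal E)=\sum_{\mathcal F}\|\pi_{\mathcal D,\mathcal F}-\pi_{\mathcal E,\mathcal F}\|^2.$$
The right side vanishes if $\mathcal D$ and $\mathcal E$ are braided equivalent. Conversely, suppose it vanishes. Taking $\mathcal F=\mathcal D$ and $\mathcal F=\mathcal E$ shows that each category is a condensate of the other. Comparing Frobenius–Perron dimensions, they are braided equivalent. So for $g\gg0$,
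$$V_g(\mathcal D)\cong V_g(\mathcal E)\iff\mathcal D\simeq\mathcal E\text{ as braided categories}.\tag{6.3}$$

(1) Two fusion categories are Morita equivalent exactly when their centres are braided equivalent [EGNO, Thm. 8.12.3]. So (6.3) gives the first claim. The character of $TV_g(\mathcal C)$ at a mapping class is the Turaev–Viro invariant of its mapping torus. A semisimple representation is determined by its character. This gives the second claim.

(2) Let $p$ be a common multiple of the orders of all twists in both categories. The surgery formula shows that the invariant of the lens space $L(p,1)$ is $\xi^{\pm1}$, where the sign depends only on conventions. So the two categories have the same $\xi$.

The character of $V_g$ at an extended mapping class is the invariant of the mapping torus times a power of $\xi$, with an exponent that does not depend on the category. Hence the representations are isomorphic. By (6.3), the categories are braided equivalent. In a positive category $d_x=\mathrm{FPdim}(x)$, so the equivalence preserves dimensions and is ribbon. ∎
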